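\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ou}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\nec}{\overline{NE}_1}
\newcommand{\nm}{\overline{NM}_1}
\newcommand{\rc}{\overline{RC}_1}
\newcommand{\nep}{\overline{NE}{}_1^{\,+}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{The cone of nef curves along the canonical hyperplane}
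\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cone theorem of Batyrev, Araujo and Lehmann describes the nef curve classes of a klt pair
$(X,\Delta)$ modulo the pseudo-effective classes of nonnegative $(K_X+\Delta)$-degree.
We show that the cone of nef curves needs to be enlarged only in strictly positive degree.
For rationally connected log canonical pairs we prove that, modulo classes of strictly positive degree,
the whole cone is the closed cone generated by movable rational curves.
On a rationally connected manifold with nef anticanonical class, rational curves of bounded
anticanonical degree suffice.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety. Inside the closed cone of curves $\nec(X)$ sits the
cone of nef curves $\nm(X)$, dual to the cone of pseudo-effective divisors.
When a Minimal Model Program $X\dashrightarrow X'$ ends with a Mori Fiber Space, the curves on its
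fibers determine a ray of $\nm(X)$ by numerical pullback, the map dual to pushforward of
divisors \cite[Section 4]{araujo}.
These rays account for a large part of $\nm(X)$.

\begin{thm*}[Cone Theorem for nef curves]
Let $(X,\Delta)$ be a $\q$-factorial klt pair. There are countably many $(K_X+\Delta)$-negative
movable rational curves $C_i$ such that
$$
\nec(X)_{K_X+\Delta\geq 0}+\nm(X)=\nec(X)_{K_X+\Delta\geq 0}+\sum\R_{\geq0}[C_i].
$$
\end{thm*}

The formula goes back to Batyrev's work on threefolds \cite{batyrev}.
Araujo \cite[Theorem 1.1]{araujo} and Lehmann \cite{lehmann} proved it in all dimensions, with a closure
on the right and with curves $C_i$ coming from Mori Fiber Spaces.
Das \cite[Theorem 1.9]{das} removed the closure using Birkar's boundedness theorem.
The rationality of the $C_i$ follows from a recent theorem of Xu \cite{xu}, which builds on \cite{ct}.
Wu \cite{wu} has extended the statement above to dlt pairs.

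In all these versions, the term $\nec(X)_{K_X+\Delta\geq 0}$ absorbs every nef class on the hyperplane
$K_X+\Delta=0$. It also hides negative extremal rays of $\nm(X)$, even on weak del Pezzo surfaces
\cite[Example 1.4]{araujo}. If $K_X+\Delta\equiv 0$, the formula says nothing.
Our purpose is to replace the closed half-space by the open one. Set
$$
\nep(X,\Delta)=\{0\}\cup\big\{z\in\nec(X)\ \big|\ (K_X+\Delta)\cdot z>0\big\}.
$$
A pair is called $\delta$-lc if all its log discrepancies are at least $\delta$.
We prove two structure theorems.

\begin{thm}\label{main_klt}
Let $(X,\Delta)$ be a $\q$-factorial klt pair, and choose $\delta>0$ such that it is $2\delta$-lc.
There are a constant $G$, depending only on $\dim X$ and $\delta$, and a set $\Sigma$ of classes of
free rational curves $C$ in the smooth locus of $X$, with $0<-(K_X+\Delta)\cdot C\leq G$, such that
$$
\nep(X,\Delta)+\nm(X)=\nep(X,\Delta)+\nm(X)_{K_X+\Delta=0}+\sum_{[C]\in\Sigma}\R_{\geq0}[C].
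$$
Each class in $\Sigma$ comes from a Mori Fiber Space reached by a $(K_X+\Delta')$-Minimal Model Program
with scaling, for some $\delta$-lc boundary $\Delta'\geq\Delta$.
\end{thm}

Adding $\nec(X)_{K_X+\Delta\geq0}$ to both sides gives back the Cone Theorem for nef curves.
The middle term cannot be dropped in general, as abelian varieties show.
On rationally connected varieties, rational curves account for it too.
Let $\rc(X)\subset\nm(X)$ be the closed convex cone generated by the rational curves that move in
dominating families.

\begin{thm}\label{main_rc}
Let $(X,\Delta)$ be a projective log canonical pair, and suppose that a resolution of $X$ is
rationally connected. Then
$$
\nep(X,\Delta)+\nm(X)=\nep(X,\Delta)+\rc(X).
$$
\end{thm}

When $-(K_X+\Delta)$ is nef, $\nep(X,\Delta)=0$, and both theorems describe $\nm(X)$ itself.
This extends the log Fano case \cite[Corollary 1.2]{araujo}.

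\begin{cor}\label{antinef}
Let $(X,\Delta)$ be a projective pair such that $-(K_X+\Delta)$ is nef.
\begin{enumerate}
\item If $(X,\Delta)$ is $\q$-factorial and klt, then
$\nm(X)=\nm(X)_{K_X+\Delta=0}+\sum_{[C]\in\Sigma}\R_{\geq0}[C]$.
The rays $\R_{\geq0}[C]$ accumulate only on the hyperplane $K_X+\Delta=0$.
\item If $(X,\Delta)$ is log canonical and has a rationally connected resolution, then $\nm(X)=\rc(X)$.
\end{enumerate}
\end{cor}

Peternell \cite{peternell} asked whether the $K_X$-negative part of $\nm(X)$ is locally rational
polyhedral, and whether its extremal rays come from log flips and from rational curves.
Part (1) gives a positive answer when $-K_X$ is nef.
Part (2) covers rationally connected log Calabi--Yau pairs.
For manifolds we can keep a length bound all the way to the hyperplane.

\begin{thm}\label{main_bounded}
Let $X$ be a rationally connected projective manifold with $-K_X$ nef. There is a constant $G$,
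depending on $X$, such that $\nm(X)$ is the closed cone generated by the free rational curves $C$ with
$-K_X\cdot C\leq G$.
\end{thm}

In particular, if $-K_X$ is not big, these curves fall into infinitely many numerical classes.
We do not know whether such a bound can be imposed in Theorem~\ref{main_rc} for all klt pairs.

The statements are sharp in several respects.
The boundary must be allowed to vary in Theorem~\ref{main_klt}, by \cite[Example 1.4]{araujo}.
The closure in the definition of $\rc(X)$ is needed to reach the fiber class of a rational elliptic
surface. The next examples show that the open half-space cannot be tilted, and that the assumptions on
singularities are needed.

\begin{exmp}\label{nagata}
Let $S$ be the blowup of $\p^2$ at $16$ very general points. The class $\alpha=4H-\sum E_i$ is nef, as one
sees by specializing the points to a smooth quartic. It has $\alpha^2=0$ and $K_S\cdot\alpha=4$.
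Quadratic transformations preserve these three properties \cite{nagata}.
The one centered at the three points of least multiplicity multiplies the degree by at least $5/4$.
So, for any ample $\R$-divisor $A$, there is such a class $\alpha'$ with $(K_S-A)\cdot\alpha'<0$.

Suppose that $\alpha'=\beta+\gamma$ with $\beta\in\nec(S)$ and $\gamma\in\rc(S)$. Then
$\alpha'\cdot\gamma=0$, so $\gamma\in\R_{\geq0}\alpha'$ by the Hodge index theorem. Since
$K_S\cdot\gamma\leq0$, we get $\gamma=0$.
Hence $\nm(S)\not\subset\nec(S)_{K_S-A\geq0}+\rc(S)$.
\end{exmp}

\begin{exmp}
Let $N$ be an ample divisor on a manifold $S$, and let $p:X=\p(\ou\oplus\ou(N))\to S$. There are disjoint
sections $S_0$ and $S_\infty\sim S_0+p^*N$, with $S_\infty$ nef, and
$$
-(K_X+cS_0)\equiv(2-c)S_\infty+p^*\big((c-1)N-K_S\big).
$$
Take first for $S$ an elliptic curve, and $\Delta=S_0$. Then $\nep(X,\Delta)$ and
$\nm(X)_{K_X+\Delta=0}$ are zero, and the only rational curves are the fibers.
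So the formula of Theorem~\ref{main_klt} fails for plt pairs.

Now take $S$ and $\alpha$ from Example~\ref{nagata}, $\Delta=cS_0$ with $1<c\leq2$, and $N$ sufficiently
ample. Again $\nep(X,\Delta)=0$. The nef class $S_\infty\cdot p^*\alpha$ maps to $\alpha$, so it does not
lie in $\rc(X)$. Thus Theorem~\ref{main_rc} fails for pairs arbitrarily close to being log canonical.
\end{exmp}

Section~\ref{background} collects facts about free curves and slopes.
In section~\ref{mmp} we prove Theorem~\ref{main_klt}, by running the separation argument of
\cite{batyrev} and \cite{araujo} for many boundaries at once.
The classes on the hyperplane require other methods.
In section~\ref{slopes} we approximate nef classes of nonnegative slope by rational curves, using
reduction modulo $p$.
In section~\ref{structure} we deduce Theorem~\ref{main_rc} and Corollary~\ref{antinef}.
In section~\ref{end} we cut free curves into pieces of bounded anticanonical degree and prove
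Theorem~\ref{main_bounded}.

The ground field is $\C$ unless stated otherwise, and $n=\dim X\geq1$. Boundaries are effective and may
have real coefficients.

\section{Free curves and slopes}\label{background}

In this section $X$ is a projective manifold.

\begin{defn}
For a morphism $f:C\to X$ from a projective curve, we set $[f]=f_*[C]\in N_1(X)$.
For a vector bundle $V$ on $\p^1$, we write $V\geq\ou(a)$ if all its summands have degree at least $a$.
A nonconstant $g:\p^1\to X$ is \emph{free} if $g^*T_X\geq\ou$, and \emph{very free} if
$g^*T_X\geq\ou(1)$. A \emph{free class} is the class of a free morphism.
\end{defn}

\begin{say}[Properties of free curves]\label{free}
We use the following facts from \cite[II.3, II.7, IV.3]{kollar}.
\begin{enumerate}
\item On the locus of free morphisms, $\Hom(\p^1,X)$ and its evaluation map are smooth. So a general
deformation of a free curve avoids a given subset of codimension $2$, and is transverse to a given
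prime divisor.
\item A general member of a dominating family of rational curves is free. So is every rational curve
through a very general point. Free curves have $-K_X$-degree at least $2$.
\item A sum of free classes is free.
\item If $X$ is rationally connected, every finite subset lies on a very free curve.
\end{enumerate}
By (2) and (3), every rational point in the relative interior of $\rc(X)$ is a positive rational
multiple of a free class.
\end{say}

\begin{defn}
The \emph{slope} of $\alpha\in\nm(X)$ is
$$
\mu(\alpha)=\inf_Q\frac{c_1(Q)\cdot\alpha}{\operatorname{rk}Q},
$$
where $Q$ runs through the nonzero torsion-free quotients of $T_X$.
\end{defn}

\begin{say}[Properties of the slope]\label{mu}
If $T_X\otimes\ou(H)$ is globally generated, then $\mu(\alpha)\geq-H\cdot\alpha$.
As an infimum of linear functions, $\mu$ is homogeneous and superadditive, and $\{\mu\geq0\}$ is a closed
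convex cone.

A torsion-free sheaf is locally free outside codimension $2$. Suppose that, for every subset of
codimension $2$, the class $\alpha$ is represented by a curve that avoids it and on which $T_X$ is globally
generated. Then $\mu(\alpha)\geq0$. In particular $\mu\geq0$ on $\rc(X)$.
In the same way, $\mu([g])\geq1$ for $g$ very free.
\end{say}

\begin{say}[Reduction modulo $p$]\label{modp}
Given $X$ and finitely many curves on it, we choose a finitely generated subring $A\subset\C$ over which
they are defined, together with line bundles forming a basis of $N^1(X)$.
After localizing $A$, smoothness, ampleness and splitting types are the same on all fibers.
We write $\kappa$ for an algebraic closure of the residue field of a closed point, and record classes
of curves over $\kappa$ by their degrees on the chosen line bundles.
A scheme or stack that is smooth over $A$ and has a $\kappa$-point also has a $\C$-point.
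In particular, the class of a free curve over $\kappa$ is a free class on $X$.
\end{say}

\section{The Minimal Model Program with varying boundary}\label{mmp}

In this section $(X,\Delta)$ and $\delta$ are as in Theorem~\ref{main_klt}. We prove a more precise
form of that theorem, in which $\nec(X)_{K_X+\Delta\geq0}$ is replaced by a smaller closed cone.

\begin{defn}
Let $\mathfrak D$ be the convex set of boundaries $\Delta'\geq\Delta$ such that $(X,\Delta')$ is
$\delta$-lc. Set
$$
\cB=\big\{z\in N_1(X)\ \big|\ (K_X+\Delta')\cdot z\geq0\text{ for all }\Delta'\in\mathfrak D\big\}.
$$
\end{defn}

\begin{lemma}\label{B}
We have $\nm(X)_{K_X+\Delta=0}\subset\cB\subset\nep(X,\Delta)\cup\nm(X)_{K_X+\Delta=0}$.
\end{lemma}

\begin{proof}
The first inclusion is clear. Let $z\in\cB$. Then $(K_X+\Delta)\cdot z\geq0$.
If $P\geq0$ and $(X,\Delta+2P)$ is log canonical, then $\Delta+P\in\mathfrak D$.
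Every ample class, however large, contains such a $P$. Hence $z\in\nec(X)$.
A small positive multiple of any effective divisor is also such a $P$.
Hence $z\in\nm(X)$ if $(K_X+\Delta)\cdot z=0$.
\end{proof}

The next lemma is a bounded version of an argument in \cite[Section 2.1]{wu}.

\begin{lemma}\label{mfs}
There is a constant $G=G(n,\delta)$ with the following property. Let $\Delta'\in\mathfrak D$, and let
$\varphi:X\dashrightarrow X'$ be a $(K_X+\Delta')$-Minimal Model Program ending with a Mori Fiber Space
$X'\to Y'$. Then there is a free rational curve $C$ in the smooth locus of $X$ whose class is the numerical
pullback of a curve on a general fiber, and
$$
0<-(K_X+\Delta')\cdot C\leq-(K_X+\Delta)\cdot C\leq G.
$$
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{birkar}, the $\delta$-lc Fano varieties of dimension at most $n$ occur as fibers of
a flat projective family over a base of finite type.
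By \cite[Theorem 1.1]{xu}, every klt Fano variety has a free rational curve in its smooth locus.
Such a curve deforms to the fibers over a Zariski neighborhood, with the same anticanonical degree.
Every subset of a noetherian space is quasi-compact, so these degrees can be bounded by some $G$.

Since $X'$ is $\q$-factorial and $\rho(X'/Y')=1$, a general fiber $F$ is a $\delta$-lc Fano variety.
Take a free rational curve of anticanonical degree at most $G$ in its smooth locus.
There $X'$ is smooth and $F$ has trivial normal bundle, so the curve is free in the smooth locus of $X'$.
A general deformation lies on a general fiber. It avoids the locus where $\varphi^{-1}$ is not an
isomorphism, which has codimension at least $2$. Let $C$ be its transform on $X$.
Then $D\cdot C=\varphi_*D\cdot\varphi_*C$ for every divisor $D$. The inequalities follow, because
$\Delta'\cdot C\geq\Delta\cdot C\geq0$.
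\end{proof}

\begin{thm}\label{simultaneous}
Let $\Sigma$ be the set of classes given by Lemma~\ref{mfs}, for all $\Delta'\in\mathfrak D$ and all
Minimal Model Programs with scaling. Then
$$
\cB+\nm(X)=\cB+\sum_{[C]\in\Sigma}\R_{\geq0}[C].
$$
The rays $\R_{\geq0}[C]$ accumulate only on the hyperplane $K_X+\Delta=0$.
\end{thm}

\begin{proof}
Let $H$ be ample. Only finitely many classes in $\Sigma$ have $H$-degree below a given bound, and
$|(K_X+\Delta)\cdot C|\leq G$. So the accumulation points of the classes $[C]/(H\cdot C)$ lie in
$\nm(X)_{K_X+\Delta=0}\subset\cB$. The right hand side $W$ of the formula is therefore the cone over the
convex hull of a compact subset of $\{H=1\}$. In particular it is closed.

Clearly $W\subset\cB+\nm(X)$. Suppose that $\alpha\in\nm(X)\setminus W$. Since $W\subset\nec(X)$, there is
$D\in N^1(X)$ that is positive on $W\setminus\{0\}$ and negative on $\alpha$.
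Then $D$ lies in the interior of the dual cone of $\cB$. This dual cone is the closure of the convex set
$$
\big\{t[K_X+\Delta']\ \big|\ t>0,\ \Delta'\in\mathfrak D\big\},
$$
and a convex set contains the interior of its closure. Hence $D=t[K_X+\Delta']$ with $t>0$ and
$\Delta'\in\mathfrak D$.

As $D\cdot\alpha<0$, the divisor $K_X+\Delta'$ is not pseudo-effective. By \cite{bchm}, see also
\cite[Theorem 3.9]{araujo}, a $(K_X+\Delta')$-Minimal Model Program with scaling ends with a Mori Fiber
Space. Lemma~\ref{mfs} gives $[C]\in\Sigma$ with $D\cdot C<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_klt}]
Combine Theorem~\ref{simultaneous} with Lemma~\ref{B}.
\end{proof}

\section{Rational curves and classes of nonnegative slope}\label{slopes}

In this section $X$ is a projective manifold. The following result supplies the rational curves in
Theorem~\ref{main_rc}.

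\begin{thm}\label{approx}
If $X$ is rationally connected, then $\rc(X)=\{\alpha\in\nm(X)\ |\ \mu(\alpha)\geq0\}$.
\end{thm}

We will approximate $\alpha$ by a curve on which $T_X$ is ample, and degenerate that curve to a union of
rational curves. These need not be free. We absorb them into a very free curve a small fraction at a
time, by the following variant of the smoothing of combs in \cite{kmm}.

\begin{lemma}\label{comb}
Let $w,b\geq1$ be integers. Let $g:\p^1\to X$ satisfy $g^*T_X\geq\ou(w)$, and let $p_1,\dots,p_w\in\p^1$ be
distinct. Let $h_j:\p^1\to X$ satisfy $h_j(0)=g(p_j)$ and $h_j^*T_X\geq\ou(-b)$. Then
$[g]+\frac1b\sum_j[h_j]\in\rc(X)$.
\end{lemma}

\begin{proof}
We reduce modulo $p$ as in \ref{modp}, keeping the $p_j$ distinct. Let $q$ be a large power of $p$, and
$m=\lfloor(q-1)/b\rfloor$. Set $g'(z)=g(z^q)$, and let $p_j'$ be the preimage of $p_j$.
Then $g'$ is constant on the subscheme $q\,p'_j$.

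Let $S$ be the blowup of $\p^1\times\Spec\kappa[[t]]$ at the points $(p'_j,0)$. Its special fiber is
$F=R+\sum\ell_j$, where the $\ell_j$ are the exceptional curves. Set $Z=R+q\sum\ell_j$.
If $z_j$ is a coordinate at $p'_j$, then $[z_j:t]$ is a morphism from a neighborhood of $\ell_j$ to $\p^1$.
It is an isomorphism on $\ell_j$ and is constant on $R$. Compose it with a map $\p^1\to\p^1$ of degree
$m$ sending this constant to $0$, and then with $h_j$. We get a morphism $q\ell_j\to X$ that agrees with
$g':R\to X$ on $R\cap q\ell_j=q\,p'_j$. These morphisms glue to $f:Z\to X$.

Consider the bundle $V=f^*T_X\otimes\ou_S(-Z)|_F$. We have $Z\cdot R=(q-1)w$ and $Z\cdot\ell_j=1-q$, so
$$
V|_R\geq\ou\big(qw-(q-1)w\big)\geq\ou,\qquad V|_{\ell_j}\geq\ou(q-1-mb)\geq\ou.
$$
Since $F$ is a tree, $H^1(F,V)=H^1(F,V(-y))=0$ for every smooth point $y\in F$.

The line bundle $\ou_S(F)$ is trivial. So the obstruction to extending $f$ from $Z+iF$ to $Z+(i+1)F$
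lies in $H^1(F,V)$, for every $i\geq0$. Hence $f$ extends to the formal completion of $S$, and to $S$ by
Grothendieck's existence theorem. By semicontinuity, $H^1(f^*T_X(-1))=0$ on the generic fiber.
This fiber is thus a free curve of class $q[g]+m\sum[h_j]$. By \ref{modp}, this class is free on $X$.
Divide by $q$ and let $q\to\infty$.
\end{proof}

To apply Lemma~\ref{comb} repeatedly, we must read the positivity of $g^*T_X$ from the class of $g$.
This is a Grauert--M\"ulich argument, as in \cite{lr}. The comb with conjugate teeth is
taken from \cite{kollar_local}.

\begin{lemma}\label{gm}
Let $\alpha$ be a free class. For arbitrarily large $k$, there is a free $g:\p^1\to X$ of class $k\alpha$
such that all summands of $g^*T_X$ have degree at least $k\mu(\alpha)-n+1$.
\end{lemma}

\begin{proof}
Let $K=\C(X)$, and let $x\in X(K)$ be the generic point. Over a finite extension $K'/K$ there is a free
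morphism of class $\alpha$ sending $0$ to $x$. We may take $k=[K':K]\geq2$ as large as we like.
Embed $\Spec K'$ in $\p^1_K\setminus\{\infty\}$, glue $\p^1_{K'}$ to $\p^1_K$ along it, and map $\p^1_K$
to $x$. Marking $\infty$, we get a stable map defined over $K$, on which $T_X$ is globally generated.
It is a smooth $K$-point of the generic fiber of the evaluation
$\overline{\mathcal M}_{0,1}(X,k\alpha)\to X$. The component of that fiber through it is therefore
geometrically irreducible, and its general member is a free curve with smooth domain.
So there is an irreducible open set $M\subset\Hom(\p^1,X)$ of free morphisms of class $k\alpha$
such that $e:M\times\p^1\to X$ has irreducible general fibers.

Shrink $M$ so that the splitting type $a_1\leq\dots\leq a_n$ is constant. Let $r$ be the first index
with $a_{r+1}\geq a_r+2$, or $r=n$ if there is none. Then $a_r\leq a_1+n-1$. The summands of degree greater
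than $a_r$ form a subbundle $\mathcal S\subset e^*T_X$, with quotient $\mathcal Q$. This defines a map from
$M\times\p^1$ to a Grassmann bundle of $T_X$. Its derivative along the fibers of $e$ is a homomorphism
$T_e\to\mathcal{H}om(\mathcal S,\mathcal Q)$.

On $\{g\}\times\p^1$, the target has summands of degree at most $-2$. The source is an extension of
$T_{\p^1}$ by the kernel of $H^0(g^*T_X)\otimes\ou\to g^*T_X$, so it is $\geq\ou(-1)$.
Hence the derivative vanishes, and the map is constant on the general fiber of $e$.
Thus $\mathcal Q$ is generically the pullback of a torsion-free quotient $Q$ of $T_X$.
A general $g\in M$ avoids the locus where $Q$ is not locally free, and so
$k\mu(\alpha)\leq(a_1+\dots+a_r)/r\leq a_1+n-1$.
\end{proof}

\begin{cor}\label{step}
Let $E$ be a prime divisor and $b\geq1$ an integer. Suppose that through a general point of $E$ there passes
a morphism $h:\p^1\to X$ of fixed class $\xi$ with $h^*T_X\geq\ou(-b)$. Let $\alpha$ be a positive multiple
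of a free class, and let $0<s<\min\{\mu(\alpha),E\cdot\alpha\}$. Then $\alpha+\frac sb\xi\in\rc(X)$.
\end{cor}

\begin{proof}
By homogeneity we may assume that $\alpha$ is free. Take $g$ as in Lemma~\ref{gm} with $k$ large, and set
$w=\lceil ks\rceil$. Then $g^*T_X\geq\ou(w)$. After a general deformation, $g$ meets $E$ at
$kE\cdot\alpha\geq w$ distinct points of $\p^1$, all mapping into a given dense open subset of $E$.
By Lemma~\ref{comb}, $k\alpha+\frac wb\xi\in\rc(X)$. The result follows by convexity.
\end{proof}

The first step of the next proof is Mori's Frobenius trick, used as in \cite{jlr}.

\begin{lemma}\label{degenerate}
Let $f:C\to X$ be a morphism from a smooth projective curve, with $f^*T_X$ ample. Then there are a birational
morphism $\pi:Y\to X$ from a projective manifold and a class $\beta=\xi_1+\dots+\xi_k\in\nm(Y)$ such that
\begin{enumerate}
\item $\mu(\beta)\geq0$ and $\pi_*\beta\in\R_{>0}[f]$, and
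\item each $\xi_i$ is the class of a family of rational curves that sweeps out a dense subset of $Y$ or of a
prime divisor $E_i\subset Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a finite cover, $C$ has genus $\gamma\geq2$. Reduce modulo $p$. By ampleness, there is $\eta>0$ such
that all rank one quotients of the pullback of $f^*T_X$ by a map of degree $q$ have degree at least $\eta q$.
Let $f'$ be the composite of $f$ with a Frobenius map of degree $q>(2\gamma-1)/\eta$. By Serre duality,
$H^1(f'^*T_X(-y))=0$ for all points $y$. The stack of maps with this property is smooth over
$\mathcal M_\gamma\times\Spec A$, and its evaluation map is smooth.
So over $\C$ there is an irreducible family of maps of class $q[f]$ that dominates $\mathcal M_\gamma$.
The bundle $T_X$ is globally generated on its members, and a general member avoids any given subset of
codimension $2$.

After a generically finite base change, the domains extend to a stable curve $\mathcal C\to B$ over a
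projective manifold, which surjects onto $\overline{\mathcal M}_\gamma$. Some fiber has only rational
components. Blowing up the corresponding point, we get a prime divisor $B_0\subset B$ over which all fibers
have this property.

Apply the flattening theorem \cite{rg} to the graph of $\mathcal C\dashrightarrow X$, resolve the base, and
normalize. We obtain $\pi:Y\to X$, a birational morphism $W\to\mathcal C$ with $W$ normal, and an
equidimensional surjection $W\to Y$. Let $\beta$ be the class in $Y$ of a general fiber of $W\to B$.
This fiber avoids the exceptional locus of $\pi$ and any given subset of codimension $2$ in $Y$.
So (1) follows from \ref{mu}.

Over the discrete valuation ring $\ou_{B,B_0}$, the surface $\mathcal C$ is resolved by chains of rational
curves, and $W$ is dominated by a sequence of point blowups of this resolution. Hence the fiber of $W$ over a
general point of $B_0$ has only rational components. Since $W\to B$ is flat there, $\beta$ is the sum of their
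classes, repeated according to multiplicity. Each component moves in a family that sweeps out a prime
divisor of $W$. By equidimensionality, the image of that divisor in $Y$ has codimension at most $1$.
Discarding the components contracted in $Y$, we get (2).
\end{proof}

The next lemma is close to results of \cite{jlr}. Its proof uses the variational description of nef classes
in \cite{lx} and the estimates of \cite{bfj}.

\begin{lemma}\label{ample}
Suppose that $n\geq2$, that $\alpha$ lies in the interior of $\nm(X)$, and that $\mu(\alpha)>0$. Then $\alpha$ is
a limit of positive multiples of classes $[f]$ with $f^*T_X$ ample.
\end{lemma}

\begin{proof}
Fix an ample $H$ with $T_X\otimes\ou(H)$ globally generated. We omit pullbacks from the notation.
The pseudo-effective classes of degree $1$ on $\alpha$ form a compact set. Let $P$ be a point of it where the
volume takes its maximum $v>0$. Then
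\begin{equation}\label{vol}
\vol(D)\leq v\max\{D\cdot\alpha,0\}^n\quad\text{for all }D\in N^1(X).
\end{equation}
Let $0<t<1$. By Fujita approximation \cite[Theorem 11.4.4]{laz}, there are a smooth birational model
$Y\to X$ and an ample $\q$-divisor $A$ on $Y$ such that $P-A$ is pseudo-effective and $A^n\geq v-t^2$.

Let $\pi:Y'\to X$ be any smooth birational model over $Y$. Consider a class $D=N-rH$ on $Y'$, with $N$ nef,
$N\cdot H^{n-1}\leq1$ and $0\leq r\leq1$. The implied constants below depend only on $X$, $H$, $\alpha$ and $P$.
The classes $\pi_*D$ are bounded, $\pi_*A\cdot\alpha\leq1$, and pushforward does not decrease volumes. So
\eqref{vol} gives
$$
\vol(A-tD)\leq v-nvt\,\pi_*D\cdot\alpha+O(t^2).
$$
If $cH-P$ is pseudo-effective, then $A^i\cdot H^{n-1-i}\cdot N\leq c^i$. So Siu's inequality
\cite[Theorem 2.2.15]{laz} gives
$$
\vol(A-tD)\geq(A+trH)^n-nt(A+trH)^{n-1}\cdot N\geq v-nt\,A^{n-1}\cdot D-O(t^2).
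$$
Comparing the two, we obtain
\begin{equation}\label{compare}
A^{n-1}\cdot D\geq v\,\pi_*D\cdot\alpha-O(t).
\end{equation}
This applies to all $D$ in a neighborhood of $0$ in $N^1(X)$. Hence the image of $A^{n-1}$ in $N_1(X)$ tends to
$v\alpha$ as $t\to0$.

Now let $Q$ be a torsion-free quotient of rank $k\geq1$ of the pullback of $T_X$ to $Y$. Choose $Y'$ on which it
induces a locally free quotient $Q'$. Then $N'=c_1(Q')+kH$ is nef, and \eqref{compare} applies to
$D=c_1(Q')/d$, where $d=n+N'\cdot H^{n-1}$.
The class $\pi_*c_1(Q')$ is the determinant of a torsion-free quotient of $T_X$, so
$u=\pi_*c_1(Q')\cdot\alpha\geq\mu(\alpha)>0$. Fix $\varepsilon>0$ with $\alpha-\varepsilon H^{n-1}$ nef. Then
$\varepsilon N'\cdot H^{n-1}\leq u+nH\cdot\alpha$. So $\pi_*D\cdot\alpha=u/d$ is bounded below by a positive
constant independent of $t$ and $Q$.

For small $t$, it follows that $c_1(Q)\cdot A^{n-1}>0$ for all $Q$. By \cite{mr}, on a general complete
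intersection curve of large multiples of $A$, the bundle $T_X$ is an iterated extension of semistable bundles
of positive degree. It is therefore ample \cite[Theorem 6.4.15]{laz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
One inclusion was noted in \ref{mu}, and the case $n=1$ is trivial. Adding a small interior class to the class
of a very free curve, we get an interior point of $\nm(X)$ of positive slope. By superadditivity, such points
are dense in $\{\mu\geq0\}$. By Lemma~\ref{ample}, it suffices to prove that $[f]\in\rc(X)$ when $f^*T_X$ is
ample. With the notation of Lemma~\ref{degenerate}, we will show that $\beta\in\rc(Y)$.

Take a very free curve on $Y$ that meets every $E_i$ and lies in none. Add to its class a rational point of the
relative interior of $\rc(Y)$. The sum $\alpha_0$ is a rational point of that relative interior. Choose a
rational number $s>0$ smaller than $\mu(\alpha_0)$ and all $E_i\cdot\alpha_0$. Choose $b\geq1$ such that
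$T_Y\geq\ou(-b)$ on the members of the $k$ families, and set $\varepsilon=s/(bk)$.

Suppose that $\alpha=\alpha_0+u\beta$ lies in the relative interior of $\rc(Y)$ for some rational $u\geq0$.
Since $\beta$ is nef and $\mu(\beta)\geq0$, we have $\mu(\alpha)>s$ and $E_i\cdot\alpha>s$.
Thus $\alpha+\frac sb\xi_i\in\rc(Y)$ for each $i$, either because $\xi_i$ is free or by Corollary~\ref{step}.
Averaging over $i$ gives $\alpha+\varepsilon\beta\in\rc(Y)$. So $\alpha+\frac\varepsilon2\beta$ is again in the
relative interior.

As $\varepsilon$ does not depend on $u$, we get $\alpha_0+u\beta\in\rc(Y)$ for arbitrarily large $u$.
Hence $\beta\in\rc(Y)$.
\end{proof}

\section{The cone of nef curves of rationally connected pairs}\label{structure}

In this section we prove Theorem~\ref{main_rc}. We show that a nef class from which nothing of positive
degree can be split off has nonnegative slope. The inequality we need is a variant of Ou's generic nefness
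theorem \cite{ou}.

\begin{lemma}\label{cp}
Let $Y$ be a projective manifold, $\Gamma$ a divisor with simple normal crossing support and coefficients in
$[0,1]$, and $N$ a nef class. Suppose that $K_Y+\Gamma+N$ is pseudo-effective. Then
$$
c_1(Q)\cdot\alpha\geq-(K_Y+\Gamma+N)\cdot\alpha
$$
for every $\alpha\in\nm(Y)$ and every torsion-free quotient $Q$ of $T_Y$.
\end{lemma}

\begin{proof}
Choose a rational boundary $\Gamma'\leq\Gamma$ close to $\Gamma$, and an ample $\q$-divisor $A$ close to $N$ with
$A-N-(\Gamma-\Gamma')$ ample. Represent $A$ by a small multiple of a general smooth divisor. By passing to the
limit, we are reduced to the boundary $\Gamma'+A$. So we may assume that $\Gamma$ is rational and $N=0$.

On a Kawamata cover $\nu:Y'\to Y$ adapted to $\Gamma$ there is the orbifold tangent bundle
$\mathcal T\subset\nu^*T_Y$. It has full rank, and the divisor of the torsion sheaf $\nu^*T_Y/\mathcal T$ is
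$\nu^*\Gamma$. Since $K_Y+\Gamma$ is pseudo-effective, \cite[Theorem 1.3]{cp} says that every quotient of
$\mathcal T^\vee$ has nonnegative degree on $\nu^*\alpha$. Equivalently, every subsheaf of $\mathcal T$ has
nonpositive degree.

Let $\cF=\ker(T_Y\to Q)$ and $\cF'=\nu^*\cF\cap\mathcal T$. Then $\nu^*\cF/\cF'$ embeds in $\nu^*T_Y/\mathcal T$.
Therefore $c_1(\cF)\cdot\alpha\leq\Gamma\cdot\alpha$. As $c_1(Q)=-K_Y-c_1(\cF)$, the lemma follows.
\end{proof}

When $X$ is not $\q$-factorial, the next lemma replaces numerical pullback.

\begin{lemma}\label{lift}
Let $\pi:Y\to X$ be a resolution of a normal projective variety. Every $\alpha\in\nm(X)$ is the image of a class
$\tilde\alpha\in\nm(Y)$ that has degree zero on all $\pi$-exceptional divisors.
\end{lemma}

\begin{proof}
Let $E$ be the sum of the exceptional prime divisors, $F=\nm(Y)_{E=0}$, and $H$ an ample divisor on $X$.
Since $\pi^*H$ is big, it is positive on $\nm(Y)\setminus\{0\}$, and so $\pi_*F$ is closed.
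If $\alpha\notin\pi_*F$, there is a Cartier divisor $D$ with $D\cdot\alpha<0$ such that $\pi^*D$ is positive on
$F\setminus\{0\}$. By compactness, $\pi^*D+mE$ is positive on $\nm(Y)\setminus\{0\}$ for large $m$, hence big.
Pushing forward, a positive multiple of $D$ is linearly equivalent to an effective divisor. This contradicts
$D\cdot\alpha<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_rc}]
Set $L=K_X+\Delta$. Let $\pi:Y\to X$ be a log resolution, and let $\Gamma$ be the sum of $\pi^{-1}_*\Delta$ and the
reduced exceptional divisor. Then $K_Y+\Gamma=\pi^*L+E$ with $E$ effective and exceptional.
\medskip

\noindent{\bf Step 1.} Let $\alpha\in\nm(X)$. Suppose that for every $\varepsilon>0$ there is a nef class $N$
such that $L+N$ is pseudo-effective and $(L+N)\cdot\alpha<\varepsilon$. We claim that $\alpha\in\rc(X)$.

Take $\tilde\alpha$ as in Lemma~\ref{lift}. By Lemma~\ref{cp}, applied to $\pi^*N$, every torsion-free
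quotient $Q$ of $T_Y$ satisfies $c_1(Q)\cdot\tilde\alpha\geq-(L+N)\cdot\alpha>-\varepsilon$.
Hence $\mu(\tilde\alpha)\geq0$. By Theorem~\ref{approx}, $\tilde\alpha\in\rc(Y)$, and so $\alpha\in\rc(X)$.
\medskip

\noindent{\bf Step 2.} Let $N$ be nef, and suppose that $L+N$ is nonnegative on $\rc(X)$. We claim that $L+N$ is
pseudo-effective.

Otherwise, for $H$ ample and some $t>0$, the class $L+N+tH$ lies on the boundary of the pseudo-effective cone.
It vanishes on some nonzero $\alpha\in\nm(X)$. By Step 1, $\alpha\in\rc(X)$. But
$(L+N)\cdot\alpha=-tH\cdot\alpha<0$, a contradiction.
\medskip

\noindent{\bf Step 3.} Suppose that $\alpha\in\nm(X)$ does not lie in $\nep(X,\Delta)+\rc(X)$. Consider the convex
cone
$$
\mathcal K=\big\{(\beta+\gamma,s)\ \big|\ \beta\in\nec(X),\ \gamma\in\rc(X),\ s\leq L\cdot\beta\big\}
\subset N_1(X)\times\R.
$$
It is closed, because a bound on $\beta+\gamma$ bounds both $\beta$ and $\gamma$. For $\varepsilon>0$ we have
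$(\alpha,\varepsilon)\notin\mathcal K$. So there are $D\in N^1(X)$ and $\lambda\in\R$ with
$$
D\cdot z\geq\lambda s\ \text{ for all }(z,s)\in\mathcal K,\qquad D\cdot\alpha<\lambda\varepsilon.
$$
Letting $s\to-\infty$ shows that $\lambda\geq0$. If $\lambda=0$, then $D$ is nef and negative on $\alpha$, which is
absurd. So we may take $\lambda=1$.

Then $N=D-L$ is nef, $D$ is nonnegative on $\rc(X)$, and $D\cdot\alpha<\varepsilon$. By Step 2, $D$ is
pseudo-effective. Since $\varepsilon$ is arbitrary, Step 1 gives $\alpha\in\rc(X)$, a contradiction.
Thus $\nm(X)\subset\nep(X,\Delta)+\rc(X)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{antinef}]
Since $\nep(X,\Delta)=0$, this follows from Theorems~\ref{main_klt}, \ref{simultaneous} and \ref{main_rc}.
\end{proof}

\section{The cone of nef curves of manifolds with nef anticanonical class}\label{end}

In this section $X$ is a projective manifold, and we prove Theorem~\ref{main_bounded}.
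Bend-and-break cuts a free curve into pieces of small anticanonical degree, but the pieces need not be
movable. We show that suitable pieces become free when grafted onto curves from a fixed bounded family.
The grafting is done by formal patching, in the manner of \cite{harbater}.

\begin{defn}
Let $g:\p^1\to X$ be a morphism, possibly constant, and let $z$ be a coordinate at $p\in\p^1$.
A \emph{patch} for $g$ at $p$, of class $\xi\in N_1(X)$, consists of
\begin{enumerate}
\item[$\bullet$] a smooth morphism $t:V\to\mathbb A^1$ and a rational map $\Psi:V\dashrightarrow X$ that is regular
outside $V_0=\{t=0\}$, and
\item[$\bullet$] an arc $\sigma:\Spec\C[[z]]\to V_0$ whose generic point lies in the domain of $\Psi$, with
$\Psi\circ\sigma=g$.
\end{enumerate}
We require that, for every very ample $H$, the base ideal of the linear system $\Psi^*|H|$ vanishes to order
$H\cdot\xi$ along $\sigma$. The \emph{lattice} of the patch is the $\C[[z]]$-module
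$d\Psi(\sigma^*T_{V_0})\subset g^*T_X\otimes\C((z))$.
\end{defn}

\begin{lemma}\label{patch}
Suppose that $g$ has patches of classes $\xi_j$ at distinct points $p_j$. Suppose that there is a globally
generated subsheaf $\cE\subset g^*T_X$ of rank $n$ whose stalk at each $p_j$ lies in the corresponding lattice.
Then $[g]+\sum\xi_j$ is zero or a free class.
\end{lemma}

\begin{proof}
We may assume that there is at least one patch and that $\infty\in U=\p^1\setminus\{p_j\}$.
Fix an arc $a:\Spec\C[[t]]\to X$ through $g(\infty)$ with Zariski dense image.
We construct, modulo successive powers of $t$, a deformation $\hat g$ of $g|_U$ and deformations
$\hat\sigma_j:\Spec\C[[z_j,t]]\to V_j$ of the arcs over $\mathbb A^1$. We require that $\hat g(\infty)=a$ and that
$\hat g=\Psi_j\circ\hat\sigma_j$ over $\C((z_j))[t]/(t^i)$.

Given these modulo $t^i$, lift them to order $i+1$ with $\hat g(\infty)=a$, using smoothness. The discrepancies
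form an element of $\bigoplus_j\cE\otimes\C((z_j))$. Since $H^1(\cE(-\infty))=0$, this element is the sum of a
section of $\cE(-\infty)$ over $U$ and of elements of the completed stalks of $\cE$ at the $p_j$.
We absorb the former into $\hat g$ and the latter into the $\hat\sigma_j$.

Next we show that $\hat g$ is algebraic. Embed $X$ by a very ample $H$, with coordinates $x_0,\dots,x_m$ such that
$x_0(g(\infty))\neq0$. Let $y$ be one of the $p_j$ or a zero of $x_0\circ g$. Near $y$, the map $\hat g$ is given by
series $F_0,\dots,F_m\in\C[[z-y,t]]$ that generate an ideal containing a power of $t$.
By Weierstrass preparation, $F_0$ is a unit times a distinguished polynomial $P_y$. Its degree is the order of
$x_0\circ g$ at $y$, plus $H\cdot\xi_j$ if $y=p_j$. So $P=\prod_yP_y\in\C[[t]][z]$ is monic of degree
$d=H\cdot([g]+\sum\xi_j)$.

The coefficients of $P\cdot(x_i/x_0)\circ\hat g\in\C(z)[[t]]$ are regular on $\mathbb A^1$ and have poles of order at
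most $d$ at $\infty$. So these series are polynomials of degree at most $d$ over $\C[[t]]$. Near $y$ they equal the
$F_i$ up to a common unit. Hence they have no common zero over the algebraic closure of $\C((t))$, and they define
a morphism $\p^1_{\C((t))}\to X$ of $H$-degree $d$.

This morphism is determined by $\hat g$, so it does not depend on $H$, and its class is $[g]+\sum\xi_j$.
It sends $\infty$ to the generic point of $X$. So it is constant, or it spreads out to a dominating family.
\end{proof}

\begin{lemma}\label{jets}
Suppose that $X$ is rationally connected. There is a finite set $\mathcal P\subset N_1(X)$ such that every
morphism $\Spec\C[z]/(z^{2n})\to X$ extends to some $h:\p^1\to X$ with $[h]\in\mathcal P$ and
$h^*T_X\geq\ou(2n)$.
\end{lemma}

\begin{proof}
By weak approximation for $X\times\p^1\to\p^1$ \cite{ht}, there are morphisms with a given jet at $0$ and any
given value at $\infty$. As $\C$ is uncountable, the values at $\infty$ of some irreducible family of them are
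dense in $X$. For a general member $h$, the bundle $h^*T_X(-2n)$ is then generated by global sections at $\infty$.
So $h^*T_X\geq\ou(2n)$. The deformations of $h$ therefore realize a Zariski neighborhood of the given jet.
Finitely many such neighborhoods cover the scheme of jets.
\end{proof}

\begin{lemma}\label{break}
Suppose that $X$ is rationally connected and $-K_X$ is nef. Let $\alpha$ be a free class. Then there is a class
$\xi$ such that
\begin{enumerate}
\item $2\leq-K_X\cdot\xi\leq n+1$,
\item $\alpha-\xi$ is zero or free, and
\item $\xi+\rho$ is free for some $\rho\in\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $X$ in $\p^m$, and let $d$ be the degree of $\alpha$. Let $\p$ be the projective space of $(m+1)$-tuples of
polynomials of degree at most $d$. Let $M$ be a component of the space of free morphisms of class $\alpha$.
It has dimension $-K_X\cdot\alpha+n$. Embed $M$ in $\p\times X$ by $f\mapsto(f,f(0))$, and let $\tilde M$ be the
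normalization of its closure.

The value of the tuple at $0$ is a section of the pullback of $\ou_\p(1)\boxtimes\ou_X(-1)$ to $\tilde M$.
So its zero locus has pure codimension $1$. For $f\in M$, the limit of $f(z/\varepsilon)$ as $\varepsilon\to0$ is
the point $(f(\infty)z^d,f(0))$, where this section vanishes. Choose a component $B$ of the zero locus whose image
contains these limits.

A general $b\in B$ determines a morphism $g_b:\p^1\to X$, a divisor $Z_b$ of common zeros containing $0$, and a
point $x_b\in X$. These data determine $b$ up to finitely many choices. By the choice of $B$, the maps
$b\mapsto x_b$ and $b\mapsto g_b(\infty)$ are dominant. In particular $g_b$ is free or constant.

Fix a very general $b$, and set $g=g_b$. Near $b$, the variety $\tilde M$ is smooth, and
$\tilde M\setminus M=B=\{t=0\}$ for a local coordinate $t$. The universal map
$\Psi:\p^1\times\tilde M\dashrightarrow X$ and the curve $\p^1\times\{b\}$ give a patch for $g$ at each $p\in Z_b$.
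To find its class $\xi_p$, restrict to a curve through $b$ transverse to $B$, and resolve $\Psi$ on the resulting
surface. Then $\xi_p$ is the class of the part of the special fiber lying over $p$. It is nonzero, and is supported
on a connected union of rational curves through $g(p)$. For $p=0$ this union also contains $x_b$. We have
$\alpha=[g]+\sum_p\xi_p$, and we set $\xi=\xi_0$.

Let $c$ be the codimension of the family $\{g_b\}$ in $\Hom(\p^1,X)$. Let $r$ be the number of points of $Z_b$ that
move when $b$ varies with $g_b$ fixed. Counting the parameters of $g_b$, $Z_b$ and $x_b$ gives
$$
-K_X\cdot\alpha+n-1=\dim B\leq(-K_X\cdot[g]+n-c)+r+n.
$$
The point $x_b$ is very general in $X$, and so is $g(p)$ for each of the $r$ moving points $p$. Since $-K_X$ is nef,
\ref{free}(2) shows that $-K_X\cdot\xi_p\geq2$ for these $p$ and for $p=0$. For the remaining points,
$-K_X\cdot\xi_p\geq0$. Hence
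$$
-K_X\cdot\xi+r+c\leq n+1.
$$
This proves (1), and shows that $c\leq n-1$.

The image of $T_bB$ in $H^0(g^*T_X)$ has codimension $c$. Let $\cE\subset g^*T_X$ be the subsheaf it generates.
It has rank $n$, because $b\mapsto g_b(\infty)$ is dominant, and it lies in the lattice of each patch.
Lemma~\ref{patch}, applied to the patches at the points $p\neq0$, gives (2).

It remains to move the patch at $0$ to another curve. Since $H^1(\cE)=0$, the length of $g^*T_X/\cE$ is
$h^0(g^*T_X)-h^0(\cE)\leq c$. So we can choose $n$ local coordinates $s=(s_1,\dots,s_n)$ on $B$ at $b$, and set the
others to zero, in such a way that $\det\big(\partial g_s(z)/\partial s\big)|_{s=0}$ has order $c'\leq c$ at $z=0$.
By Lemma~\ref{jets}, there is $h$ with $h\equiv g$ modulo $z^{2n}$, $[h]\in\mathcal P$ and $h^*T_X\geq\ou(2n)$.
As $2c'+1\leq2n$, Hensel's lemma gives $s(z)\in z^{c'+1}\C[[z]]^n$ such that $g_{s(z)}(z)=h(z)$.

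Consider the arc $\sigma(z)=(z,s(z))$ in $\p^1\times B$. Near $(0,b)$, the restriction of $\Psi$ to $\p^1\times B$
extends to a morphism, and the indeterminacy locus of $\Psi$ is $\{0\}\times B$. So, for every very ample $H$, the
base ideal of $\Psi^*|H|$ restricts to $(z^{H\cdot\xi})$ on $\p^1\times B$. Hence $\sigma$ defines a patch for $h$ of
the same class $\xi$. The Jacobian determinant still has order $c'$ along $\sigma$, so the lattice of this patch
contains $z^nh^*T_X$. Lemma~\ref{patch}, applied to the subsheaf $h^*T_X(-n\cdot0)$, shows that $[h]+\xi$ is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_bounded}]
Choose $G$ at least as large as the constant of Theorem~\ref{main_klt} and as $n+1-K_X\cdot\rho$ for all
$\rho\in\mathcal P$. Let $W$ be the closed cone generated by the free classes of anticanonical degree at most $G$.
By Corollary~\ref{antinef}(1), it suffices to show that $W$ contains every $\alpha\in\nm(X)$ with $K_X\cdot\alpha=0$.

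By Corollary~\ref{antinef}(2) and \ref{free}, $\alpha=\lim\lambda_k\alpha_k$ with $\lambda_k>0$ and $\alpha_k$ free.
Applying Lemma~\ref{break} repeatedly, we write $\alpha_k=\xi_1+\dots+\xi_{m_k}$, where
$2m_k\leq-K_X\cdot\alpha_k$ and $\xi_i+\rho_i\in W$ for some $\rho_i\in\mathcal P$. Thus
$$
\lambda_k\alpha_k+\lambda_k(\rho_1+\dots+\rho_{m_k})\in W.
$$
Since $K_X\cdot\alpha=0$, we have $\lambda_km_k\to0$. As $\mathcal P$ is finite, the second term tends to zero, and
$\alpha\in W$.
\end{proof}

\end{document}
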